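\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{Cubic Weyl sums and the large sieve for rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weyl's inequality bounds a cubic exponential sum of length $N$ by $N^{3/4+o(1)}$ when the leading coefficient lies on the minor arcs. We lower the exponent $3/4$, uniformly in the other coefficients, provided that the leading coefficient avoids $N^{\eps}$ intervals of length $N^{-3}$. The known mean value theorems leave about $N^2$ such intervals. Consequently, among the real numbers with irrationality exponent less than three, those admitting no power saving over Weyl's bound form a set of Hausdorff dimension zero. The proof converts one large Weyl sum into about $N$ rational numbers of height about $N$ that are badly distributed modulo small primes.
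\end{abstract}

\maketitle

\section{Introduction}

For $\alpha\in\R/\Z$ and $N\geq 1$ let
$$
W(\alpha;N):=\sup_{I}\ \sup_{\beta,\gamma\in\R}\Big|\sum_{n\in I}e(\alpha n^3+\beta n^2+\gamma n)\Big|,
$$
where $I$ runs over all sets of at most $N$ consecutive integers. By the method of Weyl \cite{Weyl} (see \cite[Lemma 2.4]{Vbook}), we have $W(\alpha;N)\leq N^{3/4+o(1)}$ whenever
\begin{equation}\label{eq:approx}
|\alpha-a/q|\leq q^{-2},\qquad (a,q)=1,
\end{equation}
for some $q$ with $N\leq q\leq N^2$. The exponent $3/4$ is not expected to be sharp, see \cite[Chapter 3]{Mont}. Write $\fm_\eps(N)$ for the set of $\alpha$ satisfying \eqref{eq:approx} with some $q\in[N^{1+\eps},N^{2-\eps}]$. Even the following weak prediction is open.

\begin{conjecture}\label{conj}
For every $\eps>0$ there is a $\delta>0$ such that $W(\alpha;N)\leq N^{3/4-\delta}$ for all large $N$ and all $\alpha\in\fm_\eps(N)$.
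\end{conjecture}

For the pure sum $\sum_{n\leq N}e(\alpha n^3)$, Heath-Brown \cite{HB} obtained a saving when $q$ factors suitably. Assuming the $abc$-conjecture, he deduced the exponent $5/7$ for quadratic irrationals. Kerr \cite{Kerr} improved on Weyl differencing for shorter sums, with $q$ larger than $N^2$.

For general $\alpha$ one can ask how often Conjecture \ref{conj} fails. The natural unit is an interval of length $N^{-3}$, on which $W(\alpha;N)$ varies by a bounded factor. Hua's fourth moment estimate \cite{Hua} confines the $\alpha$ at which the pure sum exceeds $N^{3/4-\delta}$ to $N^{2+4\delta+o(1)}$ such intervals. The cubic case of Vinogradov's mean value theorem \cite{Wooley}, combined with translation invariance, allows lower order terms and gives $N^{2+12\delta+o(1)}$ intervals. We know of no exponent below $2$ in the literature. See \cite{BCS} for the Hausdorff dimension of sets of large Weyl sums, and \cite{Mald} for recent estimates with general coefficients.

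In this paper we replace the exponent $2$ by an arbitrarily small one.

\begin{theorem}\label{thm:main}
Let $0<\eps\leq 1/4$ and $\delta:=10^{-7}\eps^2$. If $N$ is large enough in terms of $\eps$, then
$$
\mathcal{E}_\eps(N):=\{\alpha\in\fm_\eps(N): W(\alpha;N)>N^{3/4-\delta}\}
$$
can be covered by at most $N^{\eps}$ intervals of length $N^{-3}$.
\end{theorem}

This determines the Hausdorff dimension of the set of Diophantine numbers at which Weyl's exponent is sharp. The mean value estimates above give the upper bound $2/3$.

\begin{corollary}\label{cor:dim}
There is a set $\mathcal{X}\subset\R$ of Hausdorff dimension zero with the following property. For each irrational $\alpha\notin\mathcal{X}$ with irrationality exponent less than $3$, there is a $\delta>0$ such that $W(\alpha;N)\ll_\alpha N^{3/4-\delta}$ for all $N\geq 1$.
\end{corollary}

For a cubic sum of length $q^{2/3}$ to a prime modulus $q$, Weyl's inequality and Weil's bound both give $q^{1/2+o(1)}$. The mean value estimates do not exclude that this is attained for every $q$.

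\begin{corollary}\label{cor:mod}
For every $\eps>0$ there is a $\delta>0$ such that all but $O_\eps(Q^\eps)$ integers $q\leq Q$ satisfy
$$
\Big|\sum_{n\in I}e\Big(\frac{an^3+bn^2+cn}{q}\Big)\Big|\leq q^{1/2-\delta}
$$
for all integers $a,b,c$ with $(a,q)=1$ and all sets $I$ of at most $q^{2/3}$ consecutive integers.
\end{corollary}

We do not prove that $\mathcal{E}_\eps(N)$ is empty. Thus Conjecture \ref{conj} remains open, and we obtain nothing for a prescribed number such as $\sqrt[3]{2}$. In this respect, as in its use of the large sieve, Theorem \ref{thm:main} resembles Linnik's theorem on the least quadratic non-residue \cite{Linnik}. The only deep input is Young's large sieve inequality for rational numbers \cite{Young}.

\subsection{Notations and conventions}
As usual $e(x):=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to the nearest integer. A bar over an integer denotes its inverse to the modulus at hand, and $(\frac{\cdot}{s})$ is the Jacobi symbol. We write $\E$ for the average over a finite set.

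The number $\eps\in(0,1/4]$ is fixed, implied constants may depend on it, and $N$ is large in terms of it. We abbreviate $\fm:=\fm_\eps(N)$ and $\mathcal{E}:=\mathcal{E}_\eps(N)$. The notation $A\lesssim B$ means that $A\ll_\eta N^\eta B$ for every $\eta>0$. Our parameters are
$$
k:=\lceil 200/\eps\rceil,\quad H:=N^{1/k},\quad M:=H^{1/(20k)},\quad J:=HM,\quad S:=N\sqrt{J},\quad U:=\frac{N\log N}{J}.
$$
They satisfy
\begin{equation}\label{eq:param}
H^{200}\leq N^{\eps},\qquad M^{1/5}=N^{1/(100k^2)}\geq N^{\delta},\qquad 2MS\leq NH.
\end{equation}
The letter $p$ always denotes a prime in $(H,2H]$, and $P$ is the number of these primes. The letters $m,m'$ denote primes in $(M,2M]$. Finally,
$$
T(z):=z\min(1,M^4/|z|),\qquad T(0):=0,
$$
is the projection of $\mathbb{C}$ onto the disc of radius $M^4$. It is $1$-Lipschitz and commutes with rotations.

\subsection{Outline of proof}
Differencing a smoothed cubic sum with coefficients $\alpha,\beta,\gamma$ produces the quantities
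\begin{equation}\label{eq:g}
g(h):=N^{-1/2}e^{-2\pi h^2/N^2}e(2\alpha h^3+2\gamma h)\,\vartheta(6\alpha h,4\beta h),
\end{equation}
where
$$
\vartheta(x,y):=\sum_{n\in\Z}e^{-2\pi n^2/N^2}e(xn^2+yn).
$$
They are of size about $1$ on average, and Weyl's bound amounts to summing them trivially. So if Weyl's bound is nearly attained, then the mean of $g$ shows almost no cancellation.

Our first observation is that $g$ is an autocorrelation, hence positive definite. The bias therefore persists on the multiples of \emph{every} small integer $j$. This is differencing in arithmetic progressions, as in the $q$-analogue of van der Corput's method, see \cite{HB} and compare \cite{V86}. Here $j$ is unrelated to $q$, and we use it as a new variable of summation.

Call $x\in\R$ \emph{regular} if there are coprime integers $b,s$ with
\begin{equation}\label{eq:regular}
s\text{ odd},\qquad S<s\leq 2MS,\qquad |sx-b|\leq 1/S.
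\end{equation}
For each regular $x$ we fix one such fraction $b/s$ and call it the \emph{approximant} of $x$. The other points lie close to fractions with small denominator, and we discard them. Restricting to minor arcs on which Poisson summation yields a short closed formula is a technique also used in \cite{RT}.

\begin{prop}\label{prop:diff}
Let $\alpha\in\mathcal{E}$. Then there are $\beta,\gamma\in\R$, primes $m\neq m'$, and at least $N/H^2$ integers $1\leq u\leq U$ with the following properties. The point $6u\alpha$ is regular, the denominator of its approximant is coprime to $mm'$, and
$$
\Big|\E_p\,T(g(pmu))\,\overline{T(g(pm'u))}\Big|\geq\frac{2}{M}.
$$
\end{prop}

At a regular point, the classical transformation of theta sums (see \cite{HL}) describes $g(ju)$ for all $j\asymp J$ at once. Let
$$
\Omega:=[0,1]^6\times[J,4M^2J]\times[-2M,2M].
$$
For $\omega=(\omega_1,\ldots,\omega_6,\sigma,\tau)\in\Omega$, an integer $j\in[J,4J]$ and a residue $c$ modulo $j$, put
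$$
\Psi_j(c;\omega):=\frac{\sigma^{1/4}e^{-2\pi\omega_1j^2}e(\omega_2j^3+\omega_3j)}{\sqrt{2(\sigma-ij\tau)}}
\sum_{v\in\Z}e\Big(\frac{(\omega_4-c)v^2}{j}+\omega_5v\Big)\exp\Big(-\frac{\pi(v-\omega_6j)^2}{2(\sigma-ij\tau)}\Big),
$$
with the principal square root.

\begin{prop}\label{prop:formula}
Let $\alpha,\beta,\gamma\in\R$ and $1\leq u\leq U$. Suppose that $6u\alpha$ is regular with approximant $b/s$, and define $1\leq r<s$ by $4br\equiv-1\pmod s$. Then there are $\omega\in\Omega$ and $\kappa\in\mathbb{C}$ with $|\kappa|=1$ such that
$$
g(ju)=\kappa\Big(\frac{j}{s}\Big)\Psi_j(r\overline{s};\omega)
$$
for all integers $j\in[J,4J]$ coprime to $s$.
\end{prop}

\begin{rem}
The point $\omega$ matters only to precision $H^{-O(1)}$, so it has essentially $H^{O(1)}$ values. Apart from $\omega$ and the Jacobi symbol, the dependence on $j$ is governed by the reduction of the single rational number $r/s$ modulo $j$. The symbol $(\frac ps)$ is not a function of this reduction. We work with the two dilations $pm$ and $pm'$ in order to cancel it.
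\end{rem}

A \emph{datum} is a tuple $\mathcal{D}=(m,m',c_0,\omega)$ with $m\neq m'$, $c_0\in\Z/mm'\Z$ and $\omega\in\Omega$. For $c$ modulo $p$ we set
$$
\Phi_p^{\mathcal{D}}(c):=T(\Psi_{pm}(C;\omega))\,\overline{T(\Psi_{pm'}(C;\omega))},
$$
where $C\equiv c\pmod p$ and $C\equiv c_0\pmod{mm'}$. These functions are bounded by $M^8$, and their mean is small.

\begin{prop}\label{prop:mean}
For every datum $\mathcal{D}$ and every $p$, the mean of $\Phi_p^{\mathcal{D}}$ over $(\Z/p\Z)^\times$ has absolute value at most $M^{-2}$.
\end{prop}

Thus the rational numbers $r/s$ arising from a large Weyl sum are badly distributed modulo the primes $p$. The next proposition says that roughly the square root of all rationals of this height, at most, can behave in this way.

\begin{prop}\label{prop:sieve}
For each $p$ let $\Phi_p:(\Z/p\Z)^\times\to\mathbb{C}$ be bounded by $M^8$, with mean of absolute value at most $M^{-2}$. Then at most $NH^3$ pairs of coprime integers $1\leq r,s\leq NH$ satisfy
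\begin{equation}\label{eq:biased}
\Big|\frac1P\sum_{p\nmid rs}\Phi_p(r\overline{s})\Big|\geq\frac1M.
\end{equation}
\end{prop}

These four propositions together trap the multiples of all exceptional $\alpha$ in one small set.

\begin{prop}\label{prop:trap}
There is a set $\mathcal{B}\subset\R/\Z$ with at most $NH^{45}$ elements such that, for each $\alpha\in\mathcal{E}$, at least $N/H^2$ of the integers $1\leq u\leq N$ have $6u\alpha$ within $N^{-2}$ of $\mathcal{B}$.
\end{prop}

A single $\alpha\in\mathcal{E}$ already occupies a proportion $H^{-O(1)}$ of $\mathcal{B}$. It remains to see that different $\alpha$ have few multiples in common. Let
$$
R(\alpha,\alpha'):=\#\{1\leq u,u'\leq N:\ \|6u\alpha-6u'\alpha'\|\leq 2N^{-2}\}.
$$

\begin{prop}\label{prop:overlap}
For $\alpha,\alpha'\in\fm$ we have $R(\alpha,\alpha')\leq N$. For fixed $\alpha\in\fm$, the set of $\alpha'\in\fm$ with $R(\alpha,\alpha')>NH^{-50}$ can be covered by $O(H^{150})$ intervals of length $N^{-3}$.
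\end{prop}

Theorem \ref{thm:main} follows from the last two propositions and the Cauchy--Schwarz inequality, see Section \ref{se:main}. The corollaries are deduced in the appendix.

\section{Preliminary Lemmas}

We begin with the spacing of the multiples of a point on the minor arcs.

\begin{lemma}\label{le:spacing}
Let $\alpha\in\fm$.
\begin{enumerate}
\item[(a)] If $0<|h|\leq\frac12N^{1+\eps}$, then $\|h\alpha\|\geq\frac12N^{-2+\eps}$.
\item[(b)] For $K\geq1$ and $\Delta>0$,
$$
\#\{1\leq h\leq K:\|h\alpha\|\leq\Delta\}\ll 1+K\Delta+KN^{-1-\eps}+\Delta N^{2-\eps}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Take $q\in[N^{1+\eps},N^{2-\eps}]$ as in \eqref{eq:approx}. For $0<|h|\leq q/2$ we have $\|h\alpha\|\geq 1/q-|h|/q^2\geq 1/(2q)$, which gives (a). It also shows that a block of $\lfloor q/2\rfloor$ consecutive integers contains $O(1+q\Delta)$ solutions of $\|h\alpha\|\leq\Delta$. Since $O(1+K/q)$ blocks cover $[1,K]$, we get (b).
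\end{proof}

The next estimate is the one underlying Weyl's inequality.

\begin{lemma}\label{le:meansquare}
If $\alpha\in\fm$ and $\beta,\gamma\in\R$, then $\sum_{1\leq h\leq 4N\log N}|g(h)|^2\lesssim N$.
\end{lemma}

\begin{proof}
Squaring out and summing by parts, we have
$$
|\vartheta(x,y)|^2\leq\sum_{d\in\Z}e^{-\pi d^2/N^2}\Big|\sum_{n\in\Z}e^{-4\pi(n+d/2)^2/N^2}e(2dxn)\Big|
\ll N+\sum_{1\leq d\leq N\log N}\min\Big(N,\frac{1}{\|2dx\|}\Big).
$$
Put $x=6\alpha h$ and $\ell=12dh$. By the divisor bound,
$$
N\sum_{1\leq h\leq 4N\log N}|g(h)|^2\lesssim N^2+\sum_{1\leq \ell\leq 48(N\log N)^2}\min\Big(N,\frac1{\|\ell\alpha\|}\Big).
$$
For $\Delta\geq1/N$, Lemma \ref{le:spacing}(b) shows that $\lesssim N^2\Delta$ of these $\ell$ have $\|\ell\alpha\|\leq\Delta$. Summing over dyadic $\Delta$ bounds the last sum by $\lesssim N^2$.
\end{proof}

Most multiples of $\alpha$ are regular.

\begin{lemma}\label{le:regular}
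If $\alpha\in\fm$, then the number of $1\leq u\leq U$ for which $6u\alpha$ is not regular is $\lesssim U/M$.
\end{lemma}

\begin{proof}
We first show that $x$ is regular if $\|tx\|>1/(MS)$ for all integers $1\leq t\leq S$. Let $b_0/s_0$ be the last convergent of $x$ with $s_0\leq S$. It differs from $x$, so there is a next convergent $b_1/s_1$. From $1/(MS)<|s_0x-b_0|\leq1/s_1$ we get $S<s_1<MS$. The numbers $s_0x-b_0$ and $s_1x-b_1$ have absolute value at most $1/S$, and their product is not positive. Hence the reduced fractions $b_1/s_1$ and $(b_0+b_1)/(s_0+s_1)$ both satisfy the inequalities in \eqref{eq:regular}. One of them has odd denominator, because $(s_0,s_1)=1$.

Therefore, if $6u\alpha$ is not regular, then $u$ divides a positive integer $h\leq 6US$ with $\|h\alpha\|\leq1/(MS)$. By Lemma \ref{le:spacing}(b) and \eqref{eq:param}, the number of such $h$ is
$$
\ll 1+\frac UM+\frac{U\sqrt J}{N^{\eps}}+\frac{N^{1-\eps}}{M}\ll\frac UM.
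$$
The divisor bound finishes the proof.
\end{proof}

We also need two elementary properties of $\Psi_j$. Put $V:=M\sqrt J\log N$.

\begin{lemma}\label{le:psi}
Let $J\leq j\leq 4J$ and $\omega\in\Omega$. There are complex numbers $|a_v|\leq1$, independent of $c$, such that
$$
\Psi_j(c;\omega)=J^{-1/4}\sum_{|v-\omega_6j|\leq V}a_v\,e(-cv^2/j)+O(N^{-10}).
$$
Moreover, all first order partial derivatives of $\Psi_j(c;\omega)$ in $\omega$ are $O(H^4)$ on $\Omega$.
\end{lemma}

\begin{proof}
The factor in front of the sum defining $\Psi_j$ has modulus at most $\sigma^{-1/4}\leq J^{-1/4}$. Also
$$
\operatorname{Re}\frac{1}{\sigma-ij\tau}=\frac{1}{\sigma+j^2\tau^2/\sigma}\geq\frac{1}{68M^2J}.
$$
So the contribution of $v$ is bounded by
\begin{equation}\label{eq:gauss}
J^{-1/4}\exp\Big(-\frac{\pi(v-\omega_6j)^2}{136M^2J}\Big),
\end{equation}
and the first claim follows. Differentiating in one coordinate of $\omega$ multiplies the contribution of $v$ by $O(J^3+v^2)$. Summing this against \eqref{eq:gauss} gives $O(MJ^{13/4})=O(H^4)$.
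\end{proof}

The last lemma is the dual form of \cite[Corollary 1.4]{Young}, restricted to positive rationals. The star indicates primitive characters.

\begin{lemma}[Young]\label{le:young}
For $Q,X\geq1$, $\eta>0$ and any complex numbers $a_\chi$,
$$
\sum_{\substack{1\leq r,s\leq X\\(r,s)=1}}\Big|\sum_{d\leq Q}\ \sideset{}{^*}\sum_{\chi\bmod d}a_\chi\,\chi(r)\overline{\chi}(s)\Big|^2
\ll_\eta(Q^2+X^2)^{1+\eta}\sum_{d\leq Q}\ \sideset{}{^*}\sum_{\chi\bmod d}|a_\chi|^2.
$$
\end{lemma}

\section{Proof of Proposition \ref{prop:diff}}

\subsection{Smoothing}
A translation of $n$ does not change the leading coefficient. So by \eqref{eq:param} there are $N'\leq N$ and $\beta,\gamma_0$ with
$$
\Big|\sum_{1\leq n\leq N'}e(\alpha n^3+\beta n^2+\gamma_0n)\Big|\geq N^{3/4}M^{-1/5}.
$$
The sum equals $\int_0^1D(\theta)F(\gamma_0+\theta)\,d\theta$, where
$$
D(\theta):=\sum_{1\leq n\leq N'}e^{\pi n^2/N^2}e(-n\theta),\qquad
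F(\gamma):=\sum_{n\in\Z}e^{-\pi n^2/N^2}e(\alpha n^3+\beta n^2+\gamma n).
$$
Partial summation gives $D(\theta)\ll\min(N,\|\theta\|^{-1})$, so $\int_0^1|D|\ll\log N$. We may therefore fix $\gamma$ with $|F(\gamma)|\gtrsim N^{3/4}M^{-1/5}$.

\subsection{Differencing}
Let $j\in[J,4J]$ be an integer. We split $F(\gamma)$ into residue classes modulo $2j$ and apply the Cauchy--Schwarz inequality. Two integers in the same class can be written uniquely as $n+ju$ and $n-ju$ with $n,u\in\Z$. In the notation \eqref{eq:g} this gives
$$
|F(\gamma)|^2\leq 2j\sqrt N\sum_{u\in\Z}g(ju).
$$
Hence the sum over $u$ is $\gtrsim UM^{-2/5}$. The terms with $u=0$ or $|u|>U$ contribute $O(\sqrt N)$, which is negligible. Since $g(-h)=\overline{g(h)}$, we obtain
$$
\operatorname{Re}\,\E_u\,g(ju)\gtrsim M^{-2/5}
$$
uniformly in $j$. Here and in the rest of this section $u$ ranges over $1\leq u\leq U$. Taking $j=pm$ and averaging,
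\begin{equation}\label{eq:bias}
\operatorname{Re}\,\E_{u,p,m}\,g(pmu)\gtrsim M^{-2/5}.
\end{equation}
There are $\gtrsim N$ triples $(u,p,m)$, and $pmu\leq4N\log N$. So Lemma \ref{le:meansquare} and the divisor bound give
\begin{equation}\label{eq:L2}
\E_{u,p,m}\,|g(pmu)|^2\lesssim1.
\end{equation}

\subsection{Conclusion}
Set $G(u,p,m):=T(g(pmu))$ if $6u\alpha$ is regular and $m$ does not divide the denominator of its approximant. Otherwise set $G(u,p,m):=0$. A denominator $s\leq NH$ has $O(1)$ prime factors larger than $M$. Together with Lemma \ref{le:regular}, this shows that the second case occurs for a proportion $\lesssim1/M$ of the triples. Since $|T(z)-z|\leq M^{-4}|z|^2$, the Cauchy--Schwarz inequality and \eqref{eq:L2} yield
$$
\E_{u,p,m}\,|G(u,p,m)-g(pmu)|\lesssim M^{-1/2}.
$$
Thus \eqref{eq:bias} also holds for $G$, and another application of Cauchy--Schwarz gives
$$
\E_{m,m'}\,\E_{u,p}\,G(u,p,m)\overline{G(u,p,m')}=\E_{u,p}\,|\E_m\,G(u,p,m)|^2\gtrsim M^{-4/5}.
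$$
By \eqref{eq:L2} the terms $m=m'$ contribute $\lesssim1/M$. Hence there are $m\neq m'$ with
$$
\E_u\,\big|\E_p\,G(u,p,m)\overline{G(u,p,m')}\big|\geq\frac3M.
$$
The inner average is at most $M^8$ in modulus. Its modulus is therefore at least $2/M$ for at least $\lfloor U\rfloor M^{-9}\geq N/H^2$ values of $u$. For these $u$ the average is non-zero, so the first case in the definition of $G$ applies to both $m$ and $m'$. This proves the proposition.

\section{Proof of Proposition \ref{prop:formula}}

Write $x:=6u\alpha=b/s+\xi$ and $y:=4u\beta$, and put
$$
\sigma:=s^2/N^2,\qquad \tau:=s^2\xi.
$$
By \eqref{eq:regular} we have $J\leq\sigma\leq4M^2J$ and $|\tau|\leq2M$. With $A:=2(N^{-2}-ij\xi)$,
$$
\vartheta(jx,jy)=\sum_{n\in\Z}e\Big(\frac{jbn^2}{s}\Big)e^{-\pi An^2}e(jyn).
$$
Poisson summation modulo $s$ transforms this into
$$
\frac{1}{s\sqrt A}\sum_{v\in\Z}\exp\Big(-\frac{\pi(v-jsy)^2}{s^2A}\Big)\sum_{n\bmod s}e\Big(\frac{jbn^2+vn}{s}\Big).
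$$
As $s$ is odd and coprime to $jb$, the Gauss sum equals
$$
\epsilon_s\sqrt s\,\Big(\frac{jb}{s}\Big)e\Big(-\frac{\overline{4jb}\,v^2}{s}\Big)
=\epsilon_s\sqrt s\,\Big(\frac{jb}{s}\Big)e\Big(\frac{r\overline{j}v^2}{s}\Big),
$$
where $\epsilon_s\in\{1,i\}$ depends only on $s$, see \cite[Chapter 3]{IK}. We now use
$$
\frac{\overline j}{s}\equiv-\frac{\overline s}{j}+\frac1{js}\pmod1,\qquad s^2A=2(\sigma-ij\tau),\qquad\sqrt s=\sqrt N\sigma^{1/4}.
$$
With $\kappa:=\epsilon_s(\frac bs)$ these identities give
$$
\frac{\vartheta(jx,jy)}{\sqrt N}=\kappa\Big(\frac js\Big)\frac{\sigma^{1/4}}{\sqrt{2(\sigma-ij\tau)}}
\sum_{v\in\Z}e\Big(-\frac{r\overline sv^2}{j}+\frac{rv^2}{js}\Big)\exp\Big(-\frac{\pi(v-jsy)^2}{2(\sigma-ij\tau)}\Big).
$$
Write $sy=\ell+\omega_6$ with $\ell\in\Z$ and $0\leq\omega_6<1$, and replace $v$ by $v+j\ell$. The factor $e(-r\overline sv^2/j)$ is unchanged, while
$$
\frac{r(v+j\ell)^2}{js}=\frac rs\cdot\frac{v^2}{j}+\frac{2r\ell}{s}v+\frac{r\ell^2}{s}j.
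$$
Recalling \eqref{eq:g}, we obtain the proposition with
$$
\omega_1=\frac{u^2}{N^2},\quad \omega_2=\{2\alpha u^3\},\quad \omega_3=\Big\{2\gamma u+\frac{r\ell^2}{s}\Big\},\quad \omega_4=\frac rs,\quad \omega_5=\Big\{\frac{2r\ell}{s}\Big\},
$$
where braces denote fractional parts. Neither $\kappa$ nor $\omega$ depends on $j$.

\section{Proof of Proposition \ref{prop:mean}}

Fix $\mathcal{D}$ and $p$, and write $Z(c):=\Psi_{pm}(C;\omega)$ and $Z'(c):=\Psi_{pm'}(C;\omega)$. In this section $\E_c$ is the average over all residues modulo $p$. By the Chinese remainder theorem,
$$
e\Big(-\frac{Cv^2}{pm}\Big)=e\Big(-\frac{c\overline mv^2}{p}\Big)e\Big(-\frac{c_0\overline pv^2}{m}\Big),
$$
and the last factor does not depend on $c$. So Lemma \ref{le:psi} gives
\begin{equation}\label{eq:Z}
Z(c)=J^{-1/4}\sum_{v\in I}a_v\,e\Big(-\frac{c\overline mv^2}{p}\Big)+O(N^{-10}),
\end{equation}
where $I$ is an interval of length $2V$ and the $|a_v|\leq1$ are independent of $c$. The same holds for $Z'$, with $m'$ and an interval $I'$. Note that $V^2\lesssim M^3H$.

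\subsection{The mean before truncation}
By \eqref{eq:Z} and orthogonality,
$$
|\E_c\,Z(c)\overline{Z'(c)}|\leq J^{-1/2}\#\{(v,v')\in I\times I':\ m'v^2\equiv mv'^2\ (\mathrm{mod}\ p)\}+O(N^{-1}).
$$
Modulo $p$, the solutions of the congruence consist of the origin alone or of two lines through it. Hence the integer solutions form a union of at most two lattices. Since $m\neq m'$ are primes, $m'v^2-mv'^2$ is a non-zero multiple of $p$ at every non-zero point of these lattices. Such a point therefore has length at least $\sqrt{H/(2M)}$. It follows that each lattice has $O(1+V^2M/H)\lesssim M^4$ points in $I\times I'$, and so
\begin{equation}\label{eq:mean}
\E_c\,Z(c)\overline{Z'(c)}\lesssim M^4H^{-1/2}.
\end{equation}

\subsection{The fourth moment}
In the same way,
$$
\E_c\,|Z(c)|^4\leq J^{-1}\#\{v_1,\ldots,v_4\in I:\ v_1^2-v_2^2\equiv v_3^2-v_4^2\ (\mathrm{mod}\ p)\}+O(N^{-1}).
$$
Fix an integer $v_0\in I$ and write
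$$
d=v_1-v_2,\quad w=v_1+v_2-2v_0,\quad d'=v_3-v_4,\quad w'=v_3+v_4-2v_0.
$$
These four integers are $O(V)$, and the congruence becomes
$$
dw-d'w'\equiv2v_0(d'-d)\pmod p.
$$
There are $O(V^2)$ solutions with $d=d'=0$. For any other pair $(d,d')$, the integer $dw-d'w'$ has $O(1+V^2/p)\lesssim M^3$ possible values. Each of them is taken by $O(V\gcd(d,d')/\max(|d|,|d'|))$ pairs $(w,w')$. Moreover
$$
\sum_{1\leq d\leq2V}\frac1d\sum_{|d'|\leq d}\gcd(d,d')\lesssim V.
$$
The total number of solutions is therefore $\lesssim M^3V^2\lesssim M^5J$. The same argument applies to $Z'$, so
\begin{equation}\label{eq:fourth}
\E_c\,\big(|Z(c)|^4+|Z'(c)|^4\big)\lesssim M^5.
\end{equation}

\subsection{Conclusion}
The difference $T(z)\overline{T(z')}-z\overline{z'}$ has modulus at most $|zz'|$, and it vanishes unless $\max(|z|,|z'|)>M^4$. So it is bounded by $M^{-8}(|z|^4+|z'|^4)$. By \eqref{eq:mean} and \eqref{eq:fourth},
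$$
\E_c\,\Phi_p^{\mathcal{D}}(c)\lesssim M^4H^{-1/2}+M^{-3}\ll M^{-3}.
$$
Omitting the class $c=0$ changes the mean by $O(M^8/H)$. The proposition follows since $N$ is large.

\section{Proof of Proposition \ref{prop:sieve}}

Subtract from $\Phi_p$ its mean and expand the difference in Dirichlet characters. This gives a function
$$
\psi_p(r,s):=\sum_{\substack{\chi\bmod p\\ \chi\neq\chi_0}}a_\chi\,\chi(r)\overline\chi(s)
$$
which vanishes when $p\mid rs$, and otherwise differs from $\Phi_p(r\overline s)$ by at most $M^{-2}$. With $B:=2M^8$ we have $|\psi_p|\leq B$, and Parseval's identity gives $\sum_\chi|a_\chi|^2\leq B^2$.

Let $\mathcal{A}$ be the set of pairs to be counted. If $(r,s)\in\mathcal{A}$, then $|\sum_p\psi_p(r,s)|\geq P/(2M)$. The moduli $p$ are too small for the large sieve to be efficient, so we raise this inequality to the $k$th power. Tuples with a repeated prime contribute at most $k^2P^{k-1}B^k$. This is $o((P/M)^k)$, because $M^{9k}=H^{9/20}$ and $P\gg H/\log H$. Therefore
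\begin{equation}\label{eq:power}
\Big|\sum_d\prod_{p\mid d}\psi_p(r,s)\Big|\gg\Big(\frac PM\Big)^k\qquad\text{for }(r,s)\in\mathcal{A},
\end{equation}
where $d$ runs over the products of $k$ distinct primes from $(H,2H]$. There are at most $P^k$ such $d$, and each is at most $2^kN$.

A product of non-principal characters to distinct prime moduli is primitive. Hence
$$
\prod_{p\mid d}\psi_p(r,s)=\sideset{}{^*}\sum_{\chi\bmod d}a_\chi\,\chi(r)\overline\chi(s),\qquad
\sideset{}{^*}\sum_{\chi\bmod d}|a_\chi|^2\leq B^{2k},
$$
where $a_\chi$ is defined multiplicatively. We square \eqref{eq:power}, sum over $\mathcal{A}$, and apply Lemma \ref{le:young} with $Q=2^kN$ and $X=NH$. The result is
$$
\#\mathcal{A}\cdot\Big(\frac PM\Big)^{2k}\lesssim N^2H^2P^kB^{2k}.
$$
Since $P^k\gtrsim N$ and $M^{18k}=H^{9/10}$, we conclude that $\#\mathcal{A}\lesssim NH^{29/10}$. Thus $\#\mathcal{A}\leq NH^3$ for large $N$.

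\section{Proof of Proposition \ref{prop:trap}}

Choose a set $\Omega_0\subset\Omega$ of $O(H^{40}M^3J)$ points such that every point of $\Omega$ is within $H^{-5}$ of $\Omega_0$. There are $O(M^4)$ choices of $(m,m',c_0)$. So the number of data $\mathcal{D}$ with last entry in $\Omega_0$ is $O(H^{41}M^8)$, which is at most $H^{42}$.

Let $\mathcal{B}$ be the set of points $-\overline{4r}/s$ modulo $1$, where $1\leq r,s\leq NH$ are coprime, $s$ is odd, and \eqref{eq:biased} holds with $\Phi_p=\Phi_p^{\mathcal{D}}$ for one of these data. By Propositions \ref{prop:mean} and \ref{prop:sieve} we have $\#\mathcal{B}\leq NH^{45}$.

Now let $\alpha\in\mathcal{E}$. Take $\beta,\gamma,m,m'$ from Proposition \ref{prop:diff}, and let $u\leq U\leq N$ be one of the integers that it provides. Take $b,s,r,\omega$ from Proposition \ref{prop:formula}. Then $(r,s)=1$ and $r<s\leq NH$, by \eqref{eq:param}. As $(s,mm')=1$, we may set $c_0:=r\overline s\bmod mm'$. Choose $\omega^*\in\Omega_0$ within $H^{-5}$ of $\omega$ and let $\mathcal{D}:=(m,m',c_0,\omega^*)$.

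For $p\nmid rs$, Proposition \ref{prop:formula} and the derivative bound in Lemma \ref{le:psi} give
$$
T(g(pmu))\,\overline{T(g(pm'u))}=\Big(\frac{mm'}{s}\Big)\Phi_p^{\mathcal{D}}(r\overline s)+O\Big(\frac{M^4}{H}\Big).
$$
The sign $(\frac{mm'}{s})$ does not depend on $p$, and only $O(1)$ of the primes $p$ divide $rs$. Hence
$$
\Big|\frac1P\sum_{p\nmid rs}\Phi_p^{\mathcal{D}}(r\overline s)\Big|\geq\frac2M-O\Big(\frac{M^8}{P}\Big)\geq\frac1M.
$$
Since $b\equiv-\overline{4r}\pmod s$, this shows that $b/s\in\mathcal{B}$. Finally, $|6u\alpha-b/s|\leq S^{-2}\leq N^{-2}$ by \eqref{eq:regular}.

\section{Proof of Proposition \ref{prop:overlap}}

If two pairs $(u,u')$ and $(u,u'')$ are counted by $R(\alpha,\alpha')$, then $\|6(u'-u'')\alpha'\|\leq4N^{-2}$. By Lemma \ref{le:spacing}(a) this forces $u'=u''$. Hence $R(\alpha,\alpha')\leq N$.

For the second claim, consider the lattice of covolume one
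$$
\Lambda:=\Big\{\Big(\frac uN,\ \frac{u'}N,\ N^2(6u\alpha-6u'\alpha'-n)\Big):\ (u,u',n)\in\Z^3\Big\}.
$$
Let $\lambda_1\leq\lambda_2\leq\lambda_3$ be its successive minima for the supremum norm. The number of points of $\Lambda$ in $[-2,2]^3$ is $O(\prod_i(1+\lambda_i^{-1}))$, and $\lambda_1\lambda_2\lambda_3\asymp1$, see \cite[Chapter 12]{Dav}. In particular $\lambda_3\gg1$, and
\begin{equation}\label{eq:minima}
R(\alpha,\alpha')\ll1+\frac1{\lambda_1}+\frac1{\lambda_1\lambda_2}.
\end{equation}

We claim that $\lambda_1\lambda_2>N^{-1+\eps}/24$. Let $(u_i,u_i',n_i)$, for $i=1,2$, be linearly independent triples giving vectors of norm $\lambda_i$. Put $\theta_i:=6u_i\alpha-6u_i'\alpha'-n_i$ and $h:=u_1u_2'-u_2u_1'$. Then $|h|\leq2N^2\lambda_1\lambda_2$, and both of the numbers
\begin{align*}
u_2'\theta_1-u_1'\theta_2&=6h\alpha-(u_2'n_1-u_1'n_2),\\
u_2\theta_1-u_1\theta_2&=6h\alpha'-(u_2n_1-u_1n_2)
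\end{align*}
have absolute value at most $2\lambda_1\lambda_2/N$. Suppose that the claim fails. Then $|6h|\leq\frac12N^{1+\eps}$ and $\|6h\alpha\|\leq\frac1{12}N^{-2+\eps}$, so $h=0$ by Lemma \ref{le:spacing}(a). The two integers in brackets then have absolute value less than one, so they vanish too. All three $2\times2$ minors of the two triples are now zero, contradicting their independence.

Suppose that $R(\alpha,\alpha')>NH^{-50}$. By the claim, \eqref{eq:minima} and \eqref{eq:param}, we have $\lambda_1\ll H^{50}/N$. That is,
$$
u_1,u_1'\ll H^{50},\qquad\|6u_1\alpha-6u_1'\alpha'\|\leq|\theta_1|\ll H^{50}N^{-3}.
$$
Here $u_1'\neq0$, since otherwise Lemma \ref{le:spacing}(a) would give $u_1=0$ and then $n_1=0$. There are $O(H^{100})$ possible pairs $(u_1,u_1')$. Each confines $\alpha'$ to $6|u_1'|$ arcs of length $O(H^{50}N^{-3}/|u_1'|)$, and these arcs can be covered by $O(H^{50})$ intervals of length $N^{-3}$. This completes the proof.

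\section{Proof of Theorem \ref{thm:main}}\label{se:main}

We may assume that $\mathcal{E}$ is not empty. Let $\alpha_1,\ldots,\alpha_K$ be a maximal $N^{-3}$-separated subset of $\mathcal{E}$. By Proposition \ref{prop:trap} there are at least $KN/H^2$ pairs $(i,u)$, with $1\leq u\leq N$, for which $6u\alpha_i$ lies within $N^{-2}$ of a point of $\mathcal{B}$. Assign one such point to each pair, and let $\nu(x)$ be the number of pairs assigned to $x$. Two pairs $(i,u)$ and $(i',u')$ assigned to the same point contribute to $R(\alpha_i,\alpha_{i'})$. By the Cauchy--Schwarz inequality,
$$
\sum_{i,i'}R(\alpha_i,\alpha_{i'})\geq\sum_{x\in\mathcal{B}}\nu(x)^2\geq\frac{(KN/H^2)^2}{NH^{45}}=K^2NH^{-49}.
$$
On the other hand, Proposition \ref{prop:overlap} gives
$$
\sum_{i,i'}R(\alpha_i,\alpha_{i'})\leq K^2NH^{-50}+O(KNH^{150}).
$$
Comparing the two bounds, we find that $K\ll H^{199}$. By maximality, $\mathcal{E}$ is covered by $2K$ intervals of length $N^{-3}$. For large $N$ we have $2K\leq H^{200}\leq N^\eps$, and the theorem follows.

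\section{Appendix}

\subsection{Proof of Corollary \ref{cor:dim}}
Let $\mathcal{X}$ be the set of irrational $\alpha$ with irrationality exponent less than $3$ for which no bound $W(\alpha;N)\ll N^{3/4-\delta}$ with $\delta>0$ holds. Let $\mathcal{X}_\eps$ be the set of $\alpha$ lying in $\mathcal{E}_\eps(2^i)$ for infinitely many $i$. The series $\sum_i2^{i\eps}2^{-3it}$ converges for $t>\eps/3$. So Theorem \ref{thm:main} shows that $\mathcal{X}_\eps$ has Hausdorff dimension at most $\eps/3$.

Let $\alpha\in\mathcal{X}$. There is a $\mu\in[1,2)$ such that $\|q\alpha\|\gg_\alpha q^{-\mu}$ for all $q\geq1$. Dirichlet's theorem gives a reduced fraction $a/q$ with $q\leq N^{2-\eps}$ and $|q\alpha-a|\leq N^{-2+\eps}$, and then $q\gg_\alpha N^{(2-\eps)/\mu}$. If $\eps$ is small enough in terms of $\mu$, it follows that $\alpha\in\fm_\eps(N)$ for all large $N$. Since $W(\alpha;N)$ is non-decreasing in $N$, we must have $\alpha\in\mathcal{X}_\eps$.

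Thus $\mathcal{X}\subset\bigcup_{n\geq n_0}\mathcal{X}_{1/n}$ for every $n_0\geq4$. The dimension of $\mathcal{X}$ is therefore at most $1/(3n_0)$ for every such $n_0$, and so it is zero.

\subsection{Proof of Corollary \ref{cor:mod}}
We may assume that $\eps\leq1/4$. Let $X$ be large, let $X<q\leq2X$, and put $N:=(2X)^{2/3}$. The reduced fractions $a/q$ with $q$ in this range lie in $\fm_\eps(N)$ and are $N^{-3}$-separated modulo $1$. By Theorem \ref{thm:main}, at most $2N^\eps$ of them lie in $\mathcal{E}_\eps(N)$. If $q$ is not the denominator of one of these, then for all $a$ coprime to $q$,
$$
W(a/q;q^{2/3})\leq N^{3/4-\delta}\leq(2q)^{1/2-2\delta/3}\leq q^{1/2-\delta/2},
$$
with $\delta$ as in Theorem \ref{thm:main}. Summing over dyadic $X\leq Q$ gives the corollary, with $\delta/2$ in place of $\delta$.

\begin{thebibliography}{99}

\bibitem{BCS} R. C. Baker, C. Chen and I. E. Shparlinski, \emph{Large Weyl sums and Hausdorff dimension}, arXiv:2108.10439.

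\bibitem{Dav} H. Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, 2nd ed., Cambridge University Press, 2005.

\bibitem{HL} G. H. Hardy and J. E. Littlewood, \emph{Some problems of Diophantine approximation, II}, Acta Math. 37 (1914), 193--239.

\bibitem{HB} D. R. Heath-Brown, \emph{Bounds for the cubic Weyl sum}, J. Math. Sci. 171 (2010), 813--823.

\bibitem{Hua} L.-K. Hua, \emph{On Waring's problem}, Quart. J. Math. Oxford 9 (1938), 199--202.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.

\bibitem{Kerr} B. Kerr, \emph{On the cubic Weyl sum}, arXiv:2101.08058.

\bibitem{Linnik} Yu. V. Linnik, \emph{A remark on the least quadratic non-residue}, C. R. (Doklady) Acad. Sci. URSS 36 (1942), 119--120.

\bibitem{Mald} D. Maldague, \emph{Sharp $L^9$ and high-amplitude $L^8$ estimates for two-dimensional cubic Weyl sums with general coefficients}, arXiv:2612.07774.

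\bibitem{Mont} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, American Mathematical Society, 1994.

\bibitem{RT} M. Radziwi\l{}\l{} and N. Technau, \emph{Gap distribution of $\sqrt n \pmod 1$ and the circle method}, arXiv preprint, 2024.

\bibitem{V86} R. C. Vaughan, \emph{On Waring's problem for cubes}, J. Reine Angew. Math. 365 (1986), 122--170.

\bibitem{Vbook} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.

\bibitem{Weyl} H. Weyl, \emph{\"Uber die Gleichverteilung von Zahlen mod.\ Eins}, Math. Ann. 77 (1916), 313--352.

\bibitem{Wooley} T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. 294 (2016), 532--561.

\bibitem{Young} M. P. Young, \emph{The large sieve for self-dual Eisenstein series of varying levels}, arXiv:2208.03358.

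\end{thebibliography}

\end{document}
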